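# Corners in arbitrary finite groups: the exponent 1/16

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every large finite group $G$, a subset of $G\times G$ with no triple $(x,y),(xd,y),(x,dy)$, $d\ne1$, has density at most $\exp(-c(\log|G|/\log\log|G|)^{1/16})$. The previous exponents were $1/1200$ for general groups, $1/600$ for abelian groups and $1/178$ for $\mathbb F_2^n$. The proof uses neither Fourier analysis nor abelian subgroups.

## 1. Introduction

A *corner* in $G\times G$ is a triple $(x,y),(xd,y),(x,dy)$ with $d\neq1$. Solymosi [So, Theorem 2.1] proved that if $H$ is a subgroup of a finite group $G$, and $|H|$ is large in terms of $\alpha$, then every subset of $G\times G$ of density $\alpha$ contains a corner with $d\in H$. His proof uses the triangle removal lemma, so the threshold for $|H|$ is of tower type. For abelian groups, Shkredov [Sh] bounded the density of corner-free sets by $(\log\log|G|)^{-c}$.

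The best previous bounds I know are due to Jaber, Liu, Lovett, Ostuni and Sawhney [JLLOS]. They bound the density of a corner-free set by $\exp(-c(\log|G|)^{\beta})$, where

- $\beta=1/178$ for $G=\mathbb F_2^n$;
- $\beta=1/600$ for abelian $G$;
- $\beta=1/1200$ for arbitrary $G$, by an argument of Fox that passes to an abelian subgroup.

We improve all three bounds.

**Theorem 1.** *There are absolute constants $c,m_0>0$ with the following property. Let $H$ be a subgroup of a finite group $G$, with $|H|\ge m_0$. If $S\subseteq G\times G$ and*
$$|S|\ge |G|^2\exp\left(-c\Big(\frac{\log|H|}{\log\log|H|}\Big)^{1/16}\right),$$
*then $S$ contains $(x,y),(xd,y),(x,dy)$ for some $d\in H\setminus\{1\}$.*

By Behrend's construction [Be], the exponent cannot exceed $1/2$. We also obtain a quantitative form of [So, Theorem 2.2], and improve the exponent $1/1200$ of [JLLOS] for two further patterns.

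**Corollary 2.** *Let $G$ be a sufficiently large finite group and put $\alpha=\exp(-c(\log|G|)^{1/32}(\log\log|G|)^{-1/16})$, where $c>0$ is a small absolute constant.*

1. *Every subset of $G\times G$ of density at least $\alpha$ contains distinct points $(a,b),(a,b'),(e,f)$ with $ab=eb'$ and $ab'=ef$.*
2. *Every such subset contains $(x,y),(xd,y),(x,yd)$ with $d\ne1$.*
3. *Every subset of $G$ of density at least $\alpha$ contains $x,y,z$, not all equal, with $xz=y^2$.*

Both results are deduced in Section 6 from the following statement.

**Main estimate.** *Let $L$ be a sufficiently large integer. If $A\subseteq G\times G$ is corner-free and $|A|\ge e^{-L}|G|^2$, then $\log|G|\le CL^{16}\log L$, where $C$ is absolute.*

**Method and credit.** Three ideas come from [JLLOS]: measuring $A$ inside sets $\{x\in X,\ y\in Y,\ xy\in Z\}$, keeping $Z$ much denser than $X$ and $Y$, and using Hölder's inequality to remove a sparse majorant. Sifting and the positivity of odd moments are due to Kelley and Meka [KM], and in graph form to Kelley, Lovett and Meka [KLM].

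The improvement has three sources.

- A variational almost-periodicity lemma, valid in every finite group, produces metric balls that replace Bohr sets (Lemma 3).
- A direct tail estimate replaces relative sifting (Lemma 6).
- A single extremal problem replaces the density increment and the repeated pseudorandomization (Section 5).

Lemma 3 builds on Croot–Sisask sampling [CS], in the resampling form used by Fei [F]. The preprints [HKL, PRS] contain other recent work related to the Bogolyubov–Ruzsa lemma. I have not compared Lemma 3 with them and claim no priority for that lemma.

## 2. Conventions and balls

Fix a small absolute constant $\varepsilon$ with $1/\varepsilon\in\mathbb N$. Constants in $O(\cdot)$ are independent of $\varepsilon$, while those in $O_\varepsilon(\cdot)$ may depend on it. Put
$$j=L/\varepsilon,\qquad p=20L,\qquad r=200L^2/\varepsilon,\qquad k=r/\varepsilon,\qquad \ell=5kL,$$
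$$T=\ell/\varepsilon^2,\qquad D=C_\varepsilon L^{10},\qquad K=L^{17},\qquad \eta=L^{-20},\qquad \sigma=L^{-40}.$$
The constant $C_\varepsilon$ is chosen in Proposition 4, and $L$ is large in terms of $\varepsilon$ and $C_\varepsilon$. Note that $r$ is even, $k=O_\varepsilon(L^2)$, and $\ell,T=O_\varepsilon(L^3)$.

We write $\mathbf H$ and $\mathbf I$ for entropy and mutual information, with natural logarithms. We use the chain rule, data processing, Pinsker's inequality $d_{TV}\le\sqrt{\mathrm{KL}/2}$, Gibbs' inequality $\mathbf H(x)\le\mathbb Ef(x)+\log\sum e^{-f}$, and
$$d_{TV}(\mu,\nu)\le\|\sqrt\mu-\sqrt\nu\|_{\ell^2}\le\sqrt{\mathrm{KL}(\mu\|\nu)}.\tag{1}$$

A *length* on $G$ is a function $\|\cdot\|:G\to[0,\infty)$ with $\|1\|=0$, $\|g^{-1}\|=\|g\|$ and $\|gg'\|\le\|g\|+\|g'\|$. A *ball* $B$ is the set $\{\|g\|\le1\}$ together with its length. We write $B_s=\{\|g\|\le s\}$, which is a ball for the length $\|\cdot\|/s$.

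For an integer $t\ge0$, we say that $B$ *has level $t$* if
$$|B_s|\ge(\sigma^ts)^{tD}|G|\qquad\text{for all }0<s\le1.$$
The ball $G$, with the zero length, has level $0$. A ball of level $t$ also has every higher level. Its conjugates have level $t$, and $B_s$ has level $t+1$ when $\sigma\le s\le1$. If $B$ has level at most $T$, then
$$|B_{1/2}|\ge e^{-O_\varepsilon(L^{16}\log L)}|G|\ge e^{-K}|G|.\tag{2}$$

Call $B$ *regular* if $|B_{1+10\eta}|\le(1+\varepsilon)|B_{1-10\eta}|$, in analogy with Bourgain's regular Bohr sets [Bo]. If $B$ has level $t<T$, then $B_s$ is regular for some $s\in[\eta/2,\eta]$. To see this, note that $|B_{\eta/2}|\ge e^{-K}|G|$ by (2), and that $[\eta/2,\eta]$ contains at least $1/(50\eta)$ disjoint intervals of length $20\eta^2$. On one of them $\log|B_s|$ grows by at most $50\eta K\le\log(1+\varepsilon)$, and we take $s$ to be its midpoint.

We denote this regular ball by $B^\flat$. It has level $t+1$. If $B$ is itself regular, then multiplying it by at most ten copies of $B^\flat$, on either side, increases its size by a factor of at most $1+\varepsilon$.

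## 3. Almost-periodicity in an arbitrary group

**Lemma 3.** *Let $B$ have level at most $T$, and let $1\le\ell_1,\ell_2\le L^7$. Let $A_1,A_2\subseteq G$ be nonempty, with*
$$|A_1B|\le e^{\ell_1}|A_1|,\qquad |BA_2|\le e^{\ell_2}|A_2|.$$
*Suppose that $S\subseteq G$ contains $a_1a_2$ for at least a $1-2\varepsilon$ fraction of the pairs in $A_1\times A_2$. Then there are independent random elements $x_1,x_2$ of $G$ and a ball $R\subseteq B$ such that*
$$\Pr(x_1wx_2\in S\text{ and }x_2\in BA_2)\ge1-6\varepsilon\qquad(w\in R),\tag{3}$$
$$|R_s|\ge(\sigma s)^{O_\varepsilon(\ell_1\ell_2)}|B_{\sigma s}|\qquad(0<s\le1).\tag{4}$$

*Proof.* **The choice of $x_1,x_2$ and $R$.** Put $d_1(x)=\min_{a\in A_1}\|a^{-1}x\|$ and $d_2(x)=\min_{a\in A_2}\|xa^{-1}\|$. By (2),
$$\sum_xe^{-Kd_i(x)}\le e^{\ell_i}|A_i|+|B|\le e^{2\ell_i}|A_i|.$$
For a random element $x$, define
$$\Phi_i(x)=2\ell_i+\log|A_i|-\mathbf H(x)+2K\,\mathbb Ed_i(x).$$
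Gibbs' inequality gives $\Phi_i(x)\ge K\,\mathbb Ed_i(x)\ge0$.

Let $\lambda_i=\lceil2\ell_i/\varepsilon\rceil$. By compactness, we may choose independent $x_1,x_2$ maximizing
$$\Pr(x_1x_2\in S)-\Phi_1(x_1)/\lambda_1-\Phi_2(x_2)/\lambda_2.\tag{5}$$
The uniform distributions on $A_1,A_2$ give a value of at least $1-4\varepsilon$. Hence
$$\Pr(x_1x_2\in S)\ge1-4\varepsilon,\qquad \Phi_i(x_i)\le\lambda_i,\qquad \Pr(x_2\notin BA_2)\le\lambda_2/K\le\varepsilon.$$

Let $\mu_w$ be the law of $wx_2$. The function $N(w)=\|\sqrt{\mu_w}-\sqrt{\mu_1}\|_{\ell^2}$ is a length, since left translations are isometries of $\ell^2(G)$. Let $R$ be the ball of the length $\max(\|w\|,N(w)/\varepsilon)$. Then (3) follows from (1).

**A sampling experiment.** To prove (4), fix $s$ and put
$$n=\lceil8\lambda_2/(\varepsilon s)^2\rceil,\qquad \varrho=1/(8K\sqrt n).$$
Then $\sigma s\le\varrho\le s/2$. Let $\omega$ be uniform on $B_\varrho$. An *observation of type 1* is $a\omega$, where $a$ is a fresh independent copy of $x_1$. An *observation of type 2* is $\omega^{-1}b$, where $b$ is a fresh independent copy of $x_2$.

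Let $\mathbf c$ be a list of observations, $n_i$ of them of type $i$. Let $\omega'$ be a conditionally independent copy of $\omega$ given $\mathbf c$. All these variables are independent of $(x_1,x_2)$. Put
$$\tau=\omega\omega'^{-1},\qquad\Delta=\mathbf H(\tau x_2)-\mathbf H(x_2).$$
Then $\|\tau\|\le2\varrho$, and $\tau^{-1}$ has the same law as $\tau$. Conditioning $\tau x_2$ on $(\mathbf c,\omega)$ shows that
$$\mathbf I(\omega;\omega^{-1}x_2\mid\mathbf c)=\mathbf H(\omega'^{-1}x_2\mid\mathbf c)-\mathbf H(x_2)\le\Delta.\tag{6}$$

Given $\mathbf c$, the vectors $\sqrt{\mu_{\omega^{-1}}}$ and $\sqrt{\mu_{\omega'^{-1}}}$ are independent and identically distributed, and their distance is $N(\tau)$. Let $\nu_{\mathbf c}$ be the conditional law of $\omega^{-1}x_2$. A variance is at most the mean squared distance to any fixed vector, so (1) and (6) give
$$\mathbb EN(\tau)^2\le2\,\mathbb E\|\sqrt{\mu_{\omega^{-1}}}-\sqrt{\nu_{\mathbf c}}\|_{\ell^2}^2\le2\Delta.\tag{7}$$

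**Bounding $\Delta$.** We claim that
$$\Delta\le\min\big(2\lambda_2,\ \lambda_2^2/n_1+1/n\big),\tag{8}$$
where the second bound is omitted if $n_1=0$. The first bound follows from $0\le\Phi_2(\tau x_2)\le\lambda_2-\Delta+4K\varrho$.

For the second bound, we compare $x_2$ with $\tau x_2$ in (5). Write the observations of type 1 as $a_i\omega$. The $a_i$ are independent, so
$$\sum_i\mathbf I(a_i;\tau x_2)\le\mathbf I((a_i)_i,\tau;\tau x_2)=\Delta.$$
Choose $i$ with $\mathbf I(a_i;\tau x_2)\le\Delta/n_1$. The pairs $(\mathbf c,\omega')$ and $(\mathbf c,\omega)$ have the same law, so $a_i\tau=(a_i\omega)\omega'^{-1}$ has the law of $x_1$. It is also independent of $x_2$. Thus $\Pr(a_i\tau x_2\in S)=\Pr(x_1x_2\in S)$, and Pinsker's inequality gives
$$\Pr(x_1\tau x_2\in S)\ge\Pr(x_1x_2\in S)-\sqrt{\Delta/(2n_1)}.$$

Next let $F(\tau,x)=d_2(\tau x)-d_2(x)$. We have $|F|\le2\varrho$ and $F(\tau^{-1},\tau x)=-F(\tau,x)$. By the symmetry of $\tau$, together with (1) and (7),
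$$2\,\mathbb EF(\tau,x_2)=\mathbb E\big[F(\tau^{-1},x_2)-F(\tau^{-1},\tau x_2)\big]\le4\varrho\,\mathbb EN(\tau)\le4\varrho\sqrt{2\Delta}.$$
Therefore $\Phi_2(\tau x_2)\le\Phi_2(x_2)-\Delta+\sqrt{\Delta/(2n)}$. Maximality in (5) now gives
$$\Delta\le\lambda_2\sqrt{\Delta/(2n_1)}+\sqrt{\Delta/(2n)},$$
which proves (8).

**Total information.** By (6), the right side of (8) bounds the information about $\omega$ added by one more observation of type 2. Inversion interchanges the two types: replace $(x_1,x_2,A_1,A_2,S)$ by $(x_2^{-1},x_1^{-1},A_2^{-1},A_1^{-1},S^{-1})$. So the same bound, with the indices exchanged, holds for type 1.

Now build $\mathbf c$ in $n$ rounds, each consisting of $\lambda_2$ observations of type 1 and $\lambda_1$ of type 2. Once $m$ rounds are complete, an observation of type $i$ adds information at most $2\lambda_i/\max(m,1)$. By the chain rule,
$$\mathbf I(\omega;\omega')\le\mathbf I(\omega;\mathbf c)\le4\lambda_1\lambda_2(2+\log n).$$

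For the final list, (7) and (8) give $\mathbb EN(\tau)^2\le4\lambda_2/n\le(\varepsilon s)^2/2$. Hence $\Pr(\omega\omega'^{-1}\in R_s)\ge1/2$. If $\omega,\omega'$ were independent, this event would have probability at most $|R_s|/|B_\varrho|$. Data processing gives
$$\mathbf I(\omega;\omega')\ge\tfrac12\log(|B_\varrho|/|R_s|)-\log2.$$
Since $n\le(\sigma s)^{-2}$ and $\varrho\ge\sigma s$, this proves (4). ∎

**Proposition 4.** *Let $1\le i\le L$ be an integer and let $Q$ have level $t\le T-i-3$. Let $U,V,E\subseteq G$ be nonempty and put $\varphi(x)=\mathbb E_{v\in V}1_U(xv)$. Suppose that*
$$|QV|\le e^{3i\ell/\varepsilon}|V|,\qquad\sum_{x\in E}\varphi(x)^k\ge\Lambda^k|EQ|,\qquad\Lambda\ge e^{-\ell}.$$
*Then there are a regular ball $R\subseteq Q$ of level $t+i+3$ and elements $g\in G$, $g'\in QV$ with*
$$|U\cap gRg'|\ge(1-7\varepsilon)\Lambda|R|.$$

*Proof.* Put $h=3i\ell/\varepsilon$, $Q'=Q^\flat$ and $Q''=(Q')^\flat$. For $\mathbf z\in(QV)^k$, let
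$$A_1(\mathbf z)=\{x\in EQ':xz_m\in U\text{ for all }m\},\qquad A_2(\mathbf z)=\{x\in Q':x^{-1}z_m\in V\text{ for all }m\}.$$
A pair $(a_1,a_2)\in EQ'\times Q'$ lies in $A_1(\mathbf z)\times A_2(\mathbf z)$ for exactly $|V|^k\varphi(a_1a_2)^k$ tuples $\mathbf z$. Hence
$$\sum_{\mathbf z}|A_1||A_2|\ge|V|^k\Lambda^k|EQ||Q'|.$$
We also have $\sum_{\mathbf z}|A_2|=|V|^k|Q'|$ and $\sum_{\mathbf z}|A_1|\le e^{kh}|V|^k|EQ|$.

Choose $\mathbf z$ with probability proportional to $|A_1||A_2|$. By these three estimates, each of the inequalities
$$|A_1|\ge\varepsilon\Lambda^k|EQ|,\qquad|A_2|\ge\varepsilon\Lambda^ke^{-kh}|Q'|$$
fails with probability at most $\varepsilon$. Let $S=\{\varphi\ge(1-\varepsilon)\Lambda\}$. The expected fraction of pairs in $A_1\times A_2$ with product outside $S$ is at most $(1-\varepsilon)^k\le\varepsilon$. So for some $\mathbf z$, both inequalities hold and this fraction is at most $2\varepsilon$.

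Since $A_1Q''\subseteq EQ$ and $|Q''A_2|\le2|Q'|$, Lemma 3 applies to $Q''$ with $\ell_1=2k\ell$ and $\ell_2=2kh$. Here $\ell_1\ell_2=O_\varepsilon(iL^{10})$. Choose $C_\varepsilon$ so that the exponent in (4) is at most $iD$. The resulting ball $R'$ satisfies
$$|R'_s|\ge(\sigma s)^{iD}(\sigma^{t+3}s)^{(t+2)D}|G|,$$
so it has level $t+i+2$.

Put $R=(R')^\flat$, and take $w\in R$ and $v\in V$ uniformly and independently. By (3), with probability at least $(1-7\varepsilon)\Lambda$ we have both $x_1wx_2v\in U$ and $x_2\in Q''A_2\subseteq Q$. Fixing suitable values of $g=x_1$ and $g'=x_2v$ finishes the proof. ∎

## 4. Two lemmas on kernels

A *kernel* is a function $M:\mathcal X\times\Omega\to[0,\infty)$ on finite sets, where $\mathcal X$ carries a measure $\mu$ of total mass at most $1$ and $\Omega$ carries the uniform probability measure. Its *row means* and *codegrees* are
$$m(x)=\mathbb E_zM(x,z),\qquad P_M(x,x')=\mathbb E_zM(x,z)M(x',z).$$

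The first lemma is the positivity argument of [KM, KLM].

**Lemma 5.** *Let $\sqrt\varepsilon\le\delta\le1/2$. Let $M,N$ be kernels on $\mathcal X\times\Omega$ and $\mathcal Y\times\Omega$, with all row means in $[1-\delta,1+\delta]$. If $\|P_M\|_{k/6},\|P_N\|_{k/6}\le1+\delta$, then*
$$\|\mathbb E_zM(x,z)N(y,z)-1\|_{L^r(\mathcal X\times\mathcal Y)}=O(\delta).$$

*Proof.* Divide each row by its mean. It suffices to prove the conclusion for the new kernels, whose codegrees have $L^{k/6}$ norm at most $e^{O(\delta)}$.

Put $u_x=M(x,\cdot)-1$, $v_y=N(y,\cdot)-1$ and $f(x,x')=\langle u_x,u_{x'}\rangle=P_M(x,x')-1$. Then $\int f^{r+1}=\|\int u_x^{\otimes(r+1)}\|^2\ge0$. Since $r+1$ is odd, it follows that $\|f\|_{r+1}\le2\|f_+\|_{r+1}$. Bernoulli's inequality gives $f_+\le\delta P_M^{1/\delta}$. As $(r+1)/\delta\le k/6$,
$$\|f\|_r\le2\delta\|P_M\|_{k/6}^{1/\delta}=O(\delta).$$
The same holds for $N$. Finally, by Cauchy–Schwarz,
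$$\iint\langle u_x,v_y\rangle^r=\Big\langle\int u_x^{\otimes r},\int v_y^{\otimes r}\Big\rangle\le\|P_M-1\|_r^{r/2}\|P_N-1\|_r^{r/2}.\qquad∎$$

**Lemma 6.** *Let $M$ be a kernel with values in $\{0,\kappa\}$, where $0<\kappa\le e^\ell$. For $S\subseteq\mathcal X$, put $M_S(z)=\mu(S)^{-1}\int_SM(x,z)\,d\mu(x)$. Assume that*

*(a) $\|M_S\|_j\le e^{O(\varepsilon)}\mu(S)^{-1/k}$ whenever $\mu(S)\ge e^{-\ell}$;*

*(b) $\|\mathbb E_{z\in V}M(\cdot,z)\|_k\le e^{7L}$ whenever $V\subseteq\Omega$ has density at least $e^{-2j\ell}$.*

*Then $\int(m-1)_+\,d\mu=O(\varepsilon)$. Moreover, if $\varepsilon\le\delta\le1/2$ and $\mathcal X_0=\{|m-1|\le\delta\}$, then*
$$\|P_M\|_{L^{k/6}(\mathcal X_0\times\mathcal X_0)}\le1+O(\delta).$$

*Proof.* Let $\tau=\mu\{m>1\}$. If $\tau\ge e^{-\ell}$, then (a) bounds $\int(m-1)_+$ by $e^{O(\varepsilon)}\tau^{1-1/k}-\tau$. This is $O(\varepsilon)$, because $\tau^{1-1/k}\le\tau+1/k$. If $\tau<e^{-\ell}$, then (b) with $V=\Omega$ bounds the integral by $e^{7L}\tau^{1-1/k}\le\varepsilon$.

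For the second assertion, suppose that $\{P_M>\lambda\}\cap\mathcal X_0^2$ has measure $2\tau>0$. We show that
$$\lambda\le\lambda_0\tau^{-3/k},\qquad\text{where }\lambda_0=1+O(\delta).\tag{9}$$
This says that the tail at $\lambda$ has measure at most $2(\lambda_0/\lambda)^{k/3}$. Integrating gives $\int_{\mathcal X_0^2}P_M^{k/6}\le3\lambda_0^{k/6}$, as required.

*Case $\tau<e^{-\ell}$.* For $x\in\mathcal X_0$, the support of $M(x,\cdot)$ has density at least $e^{-\ell}/2$. Thus (b) gives $\|P_M(x,\cdot)\|_k\le2e^{7L}$. Hence $\lambda\le2e^{7L}\tau^{-1/k}\le\tau^{-3/k}$.

*Case $\tau\ge e^{-\ell}$.* Let
$$S_x=\{x'\in\mathcal X_0:P_M(x,x')>\lambda\},\qquad U=\{x\in\mathcal X_0:\mu(S_x)\ge\tau\}.$$
Then $\mu(U)\ge\tau$. For $x\in U$ we have $\lambda\le\mathbb E_zM(x,z)M_{S_x}(z)$. By Hölder's inequality,
$$\mu(U)\Big(\frac\lambda{1+\delta}\Big)^j\le J:=\int_U\mathbb E_zM(x,z)M_{S_x}(z)^j\,d\mu(x).$$

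For $\mathbf x=(x_1,\dots,x_j)\in\mathcal X^j$, put
$$f_{\mathbf x}(x)=1_U(x)\prod_i\frac{1_{S_x}(x_i)}{\mu(S_x)},\qquad g_{\mathbf x}(z)=\prod_iM(x_i,z).$$
Then
$$J=\iint f_{\mathbf x}(x)\,\mathbb E_zM(x,z)g_{\mathbf x}(z)\,d\mu(x)\,d\mu^j(\mathbf x).$$
Each $g_{\mathbf x}$ is $\kappa^j$ times the indicator of a set. The tuples for which this set has density below $e^{-2j\ell}$ contribute at most $\kappa^{j+1}e^{-2j\ell}\mu(U)\le\mu(U)$ in total. For any other tuple, (b) and $f_{\mathbf x}\le\tau^{-j}$ bound the inner integral by
$$e^{7L}\|f_{\mathbf x}\|_{k/(k-1)}\|g_{\mathbf x}\|_1\le e^{7L}\tau^{-j/k}\|f_{\mathbf x}\|_1^{1-1/k}\|g_{\mathbf x}\|_1.$$

By (a), with $\Gamma=(e^{O(\varepsilon)}\tau^{-1/k})^j$,
$$\int\|f_{\mathbf x}\|_1\|g_{\mathbf x}\|_1\,d\mu^j=\int_U\|M_{S_x}\|_j^j\,d\mu\le\mu(U)\Gamma,\qquad\int\|g_{\mathbf x}\|_1\,d\mu^j\le\|M_{\mathcal X}\|_j^j\le\Gamma.$$
Hölder's inequality in $\mathbf x$ therefore gives
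$$J\le\mu(U)+e^{7L}\tau^{-j/k}\mu(U)^{1-1/k}\Gamma.$$
Divide by $\mu(U)\ge\tau$ and take $j$th roots. Since $L/j=\varepsilon$, we obtain (9). ∎

## 5. Proof of the main estimate

### 5.1. An extremal configuration

For $X,Y,Z\subseteq G$, let $\mathcal C(X,Y,Z)$ count the pairs $(x,y)\in X\times Y$ with $xy\in Z$. Let $\mathcal A(X,Y,Z)$ count those pairs that also lie in $A$.

For $n\ge1$, let $\rho_n$ be the least number such that
$$\mathcal A(X,Y,Z)\le\rho_n\mathcal C(X,Y,Z)+e^{-np}|X||Y|+e^{-nr+\varepsilon^2t}\sqrt{|X||XB||Y||BY|}$$
for all $X,Y,Z$, all $t\ge0$ and all balls $B$ of level $t$. There are finitely many underlying sets, and only the least level of each $B$ matters. So equality holds for some configuration with $\mathcal C>0$. Taking $X=Y=Z=B=G$ shows that
$$e^{-L}/2\le\rho_1\le\rho_2\le\dots\le1.$$

Choose $n$ maximizing $e^{-\varepsilon n}\rho_n$. Then $n\le2L/\varepsilon$. Put
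$$\rho=\rho_n\ge e^{-L}/2,\qquad\zeta=e^{-np}\ge e^{-r/5},\qquad\xi=e^{-nr}\ge e^{-2kL},$$
and write $\mathcal E_m=\mathcal A-e^{\varepsilon m}\rho\,\mathcal C$. Since $\rho_{n+m}\le e^{\varepsilon m}\rho$, every configuration and every integer $m\ge0$ satisfy
$$\mathcal E_m(X,Y,Z)\le\zeta e^{-mp}|X||Y|+\xi e^{-mr+\varepsilon^2t}\sqrt{|X||XB||Y||BY|}.\tag{10}$$
Fix a configuration $(X^0,Y^0,Z,B^0,t_0)$ with $\mathcal C>0$ that gives equality for $m=0$.

### 5.2. Making $X$ and $Y$ spread

We use a greedy form of Petridis's choice of a subset of minimal growth [Pe].

Let $w$ be a positive nondecreasing function on the nonempty subsets of a finite set $W$. Repeatedly remove from the remainder $R_i$ a subset $W_i$ maximizing $|W_i|/w(W_i)$. This ratio is at least $|R_i|/w(W)$, so
$$\sum_i\sqrt{|W_i|w(W_i)}\le\sqrt{w(W)}\sum_i\frac{|W_i|}{\sqrt{|R_i|}}\le2\sqrt{|W|w(W)}.$$
Consequently, if $F$ is an additive set function with $F(W)\ge\beta\sqrt{|W|w(W)}$ and $\beta>0$, then some nonempty $W'\subseteq W$ satisfies
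$$F(W')\ge\frac\beta2\sqrt{|W'|w(W')},\qquad\frac{|E|}{w(E)}\le\frac{|W'|}{w(W')}\quad(\emptyset\ne E\subseteq W').\tag{11}$$

The function $F(X,Y)=\mathcal E_0(X,Y,Z)-\zeta|X||Y|$ is additive in each variable. We apply (11) twice.

First apply it to $X^0$, with $w(E)=\min e^{2\varepsilon^2t'}|EB'|$. The minimum is over balls $B'\subseteq B^0$ and their levels $t'$. We obtain $X\subseteq X^0$. Let $(B^1,t_1)$ attain the minimum for $X$.

Then apply it to $Y^0$, with $w(E)=\min e^{\varepsilon(t'-t_1)}|B'E|$. The minimum is now over balls $B'\subseteq B^1$ and their levels $t'\ge t_1$, so $w(Y^0)\le|B^0Y^0|$. We obtain $Y\subseteq Y^0$. Let $(B,t)$ attain the minimum for $Y$. Then
$$F(X,Y)\ge\frac\xi4e^{\varepsilon^2t_1+\varepsilon(t-t_1)/2}\sqrt{|X||XB^1||Y||BY|}.$$
Comparison with (10) gives $e^{(\varepsilon/2-\varepsilon^2)(t-t_1)}\le4$, and hence $t-t_1\le3/\varepsilon$.

From now on, fix
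$$a=\frac{|X|}{|XB|},\qquad b=\frac{|Y|}{|BY|},\qquad\chi=\frac{\xi e^{\varepsilon^2t}}{\sqrt{ab}}.$$
We have shown that
$$\mathcal E_0(X,Y,Z)\ge(\zeta+\chi/4)|X||Y|.\tag{12}$$
Since $\mathcal E_0\le|X||Y|$ and $a,b\le1$, it follows that
$$\chi\le4,\qquad t\le T/2,\qquad\rho ab\ge e^{-\ell}.\tag{13}$$
By the second part of (11), every ball $B'\subseteq B$ of level $t+i$, with $i\ge0$, and every $E\subseteq G$ satisfy
$$|X\cap E|\le e^{\varepsilon(i+6)}a|EB'|,\qquad|Y\cap E|\le e^{\varepsilon(i+6)}b|B'E|.\tag{14}$$

Properties (10) and (12)–(14) are preserved by the involution $(x,y,z)\mapsto(y^{-1},x^{-1},z^{-1})$, applied also to $A$ and with $a,b$ exchanged. This is what "by symmetry" means below.

### 5.3. Choosing a window

Put $Q_0=B^\flat$ and $Q_{i+1}=Q_i^\flat$ for $i=0,1,2$. These subscripts are indices, not radii. Each $Q_i$ is regular and has level $t+i+1$.

We first localize (10). Let $u,v\in G$ and $g\in Q_2Q_0$, and let
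$$X'\subseteq X\cap uQ_2g,\qquad Y'\subseteq Y,\qquad Z'\subseteq uQ_1v.$$
Only elements of $Y'$ in $g^{-1}Q_2Q_1v$ contribute to $\mathcal E_m(X',Y',Z')$, so discard the others. The ball $B'=g^{-1}Q_3g$ lies in $B$. Regularity and (14) give
$$|X'B'|\le2|Q_2|,\quad|B'Y'|\le2|Q_1|,\quad|X'|\le2a|Q_2|,\quad|Y'|\le2b|Q_1|.$$
Thus, with $\tau=|X'|/(2a|Q_2|)\le1$, inequality (10) gives
$$\mathcal E_m(X',Y',Z')\le O\big(\zeta e^{-mp}\tau+\chi e^{-mr}\sqrt\tau\big)\,ab|Q_1||Q_2|.\tag{15}$$

For $(u,v)\in XB\times BY$, put
$$\psi(u,v)=\frac{\mathcal E_0(X\cap uQ_0,\ Y\cap Q_0v,\ Z\cap uQ_1v)}{ab|Q_0||Q_1|}.$$
Each element of $uQ_0$ lies in $uQ_2g$ for exactly $|Q_2|$ elements $g$, all in $Q_2Q_0$. Summing (15) over $g$ gives $\psi(u,v)\le O(\zeta+\chi)$.

Each pair counted by $\mathcal C(X,Y,Z)$ appears in the same number of windows $(u,v)$, namely
$$\#\{(q,q')\in Q_0\times Q_0:qq'\in Q_1\}\ge|Q_0||Q_1|/2.$$
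By (12), the average of $\psi$ is therefore at least $(\zeta+\chi)/8$.

The average of $|X\cap uQ_0|$ over $u\in XB$ is $a|Q_0|$, and by (14) its maximum is at most $(1+O(\varepsilon))a|Q_0|$. So it is below $(1-\sqrt\varepsilon)a|Q_0|$ for only an $O(\sqrt\varepsilon)$ fraction of $u$. The same holds for $Y$. These exceptional windows contribute at most $O(\sqrt\varepsilon)(\zeta+\chi)$ to the average of $\psi$. Hence some other window has $\psi(u,v)\ge\zeta/10$.

Restrict $X,Y,Z$ to this window. Translate them, and $A$, by $(x,y,z)\mapsto(u^{-1}x,yv^{-1},u^{-1}zv^{-1})$, keeping the numbers $a,b$ unchanged. The set $A$ is still corner-free, (14) still holds, and (15) holds with $u=v=1$. Now $X,Y\subseteq Q_0$, $Z\subseteq Q_1$, and
$$\frac{|X|}{a|Q_0|},\ \frac{|Y|}{b|Q_0|}=1+O(\sqrt\varepsilon),\qquad\mathcal E_0(X,Y,Z)\ge\frac\zeta{10}ab|Q_0||Q_1|.\tag{16}$$

### 5.4. Counting products

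Let $U$ be one of $X,X^{-1},Y,Y^{-1}$, and let $a_U$ be $a$ or $b$ accordingly. Let $i\in\{1,L\}$. Suppose that $V$ is a nonempty subset of the product set $Q_0^3$, with $|Q_3V|\le e^{3i\ell/\varepsilon}|V|$. We claim that for every $E\subseteq G$,
$$\sum_{x\in E}\Big(\frac{\mathbb E_{v\in V}1_U(xv)}{a_U}\Big)^k\le e^{\varepsilon k(i+30)}|EQ_3|.\tag{17}$$

Suppose not. Proposition 4 then gives a regular ball $R\subseteq Q_3$ of level $t+i+7$, and elements $g,g'$, with
$$|U\cap gRg'|\ge(1-7\varepsilon)e^{\varepsilon(i+30)}a_U|R|.$$
Here $g'\in Q_0^4$. Since $gRg'$ meets $Q_0$, also $g\in Q_0^6$. So the balls $g'^{-1}R^\flat g'$ and $gR^\flat g^{-1}$ lie in $B$. Apply (14) with the first ball if $U\in\{X,Y^{-1}\}$, and with the second otherwise. This gives $|U\cap gRg'|\le(1+\varepsilon)e^{\varepsilon(i+14)}a_U|R|$, a contradiction.

Now put
$$c(z)=\frac{\#\{(x,y)\in X\times Y:xy=z\}}{ab|Q_0|}.$$
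Consider the kernels $1_X(uw)/a$ and $1_{Y^{-1}}(v^{-1}w)/b$, where $u\in Q_1Q_2$, $v\in Q_2$ and $w\in\Omega=Q_2Q_1Q_0$, all with uniform probability measures. Their row means are $1+O(\sqrt\varepsilon)$ by (16).

Apply (17) with $i=1$ to $(U,V,E)=(X,u^{-1}X,Q_1Q_2)$ and to $(Y^{-1},vY^{-1},Q_2)$. This is allowed, since $|Q_3V|\le2|Q_0|\le4e^\ell|V|$. It shows that both codegree functions have $L^k$ norm at most $1+O(\sqrt\varepsilon)$.

The inner product of row $u$ of the first kernel with row $v$ of the second is $c(uv)|Q_0|/|\Omega|$. Every $z\in Q_1$ has $|Q_2|$ representations as $uv$. Lemma 5 therefore gives
$$\big(\mathbb E_{z\in Q_1}|c(z)-1|^r\big)^{1/r}=O(\sqrt\varepsilon).$$

Write $\gamma=|Z|/|Q_1|$. By (16) and Hölder's inequality,
$$\frac\zeta{10}\le\frac{\mathcal C(X,Y,Z)}{ab|Q_0||Q_1|}=\gamma+O(\sqrt\varepsilon)\gamma^{1-1/r}.$$
The right side is at most $2\sqrt\gamma$, so $\gamma\ge\zeta^2/400\ge e^{-r}$. Thus $\gamma^{-1/r}\le e$, and we conclude that
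$$\mathcal C(X,Y,Z)=(1+O(\sqrt\varepsilon))\,ab|Q_0||Z|,\qquad\gamma\ge\zeta/20.\tag{18}$$

### 5.5. The kernels defined by $A$

For $x\in X$, $y\in Y$ and $z\in Z$, define
$$M(x,z)=\frac{1_Y(x^{-1}z)\,1_A(x,x^{-1}z)}{\rho b},\qquad N(y,z)=\frac{1_X(zy^{-1})\,1_A(zy^{-1},y)}{\rho a}.$$
Fix $g\in Q_2Q_0$, and give each point of $\mathcal X_g=X\cap Q_2g$ the mass $1/(2a|Q_2|)$. The total mass is at most $1$, and $M\le e^\ell$ by (13). We check that $M$ on $\mathcal X_g\times Z$ satisfies the hypotheses of Lemma 6.

**Hypothesis (b).** If $V\subseteq Z$ has density at least $e^{-2j\ell}$, then $|Q_3V|\le2|Q_1|\le e^{3j\ell}|V|$. Apply (17) with $i=L$, $U=Y$ and $E=\mathcal X_g^{-1}$. Since $|EQ_3|\le2|Q_2|$ and $a^{-1/k}\le e^{5L}$,
$$\|\mathbb E_{z\in V}M(\cdot,z)\|_k\le\rho^{-1}a^{-1/k}e^{\varepsilon(L+30)}\le e^{7L}.$$

**Hypothesis (a).** Let $S\subseteq\mathcal X_g$ have measure $\tau\ge e^{-\ell}$, and put
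$$W(z)=b^{-1}\,\mathbb E_{x\in S}1_{Y^{-1}}(z^{-1}x).$$
We have $|Q_3S|\le2|Q_2|\le e^{2\ell}|S|$. So (17), with $i=1$, $V=S$ and $E=Z^{-1}$, gives
$$\|W\|_{L^k(Z)}\le e^{31\varepsilon}(2/\gamma)^{1/k}\le e^{32\varepsilon}.$$
Hence $W^*=\max(W,1)$ satisfies $\|W^*\|_{2j}\le e^{33\varepsilon}$.

Put $m_*=\lfloor r^{-1}\log(1/\tau)\rfloor+1$. For $m\ge m_*$, apply (15) to $S$, $Y$ and $Z'=\{z\in Z:M_S(z)>e^{\varepsilon m}W(z)\}$. Dividing by $\rho b|S||Z|$ gives
$$\mathbb E_{z\in Z}(M_S-e^{\varepsilon m}W)_+\le\frac{O(\zeta e^{-mp}+e^{-mr}\tau^{-1/2})}{\rho\gamma}\le O(e^{L-mp})\le\varepsilon e^{-10mL}.$$
Here we used $\gamma\ge\zeta/20$, $\tau^{-1/2}\le e^{mr/2}$ and $\zeta^{-1}\le e^{r/5}$.

If $M_S/W^*>e^{\varepsilon(m+1)}$, then $M_S-e^{\varepsilon m}W\ge\varepsilon$. So this event has probability at most $e^{-10mL}$, and
$$\mathbb E(M_S/W^*)^{2j}\le e^{2L(m_*+1)}+\sum_{m\ge m_*}e^{2L(m+2)-10mL}\le2e^{2L(m_*+1)}.$$
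Thus $\|M_S/W^*\|_{2j}\le e^{\varepsilon(m_*+2)}\le e^{3\varepsilon}\tau^{-1/k}$. Cauchy–Schwarz gives $\|M_S\|_j\le e^{36\varepsilon}\tau^{-1/k}$, which is (a).

By symmetry, Lemma 6 also applies to $N$ on $\mathcal Y_{g'}\times Z$ for $g'\in Q_0Q_2$. Here $\mathcal Y_{g'}=Y\cap g'Q_2$, and each point has mass $1/(2b|Q_2|)$.

### 5.6. Conclusion

Let $m(x)=\mathbb E_{z\in Z}M(x,z)$. Summing the first conclusion of Lemma 6 over $g$ gives
$$\sum_{x\in X}(m(x)-1)_+=O(\varepsilon)\,a|Q_0|.$$
On the other hand, (16) and (18) give
$$\sum_{x\in X}m(x)=\frac{\mathcal A(X,Y,Z)}{\rho b|Z|}\ge(1-O(\sqrt\varepsilon))\,a|Q_0|.$$
Since $|X|=(1+O(\sqrt\varepsilon))a|Q_0|$, it follows that $\sum_x|m(x)-1|=O(\sqrt\varepsilon)a|Q_0|$.

Call $x$ *good* if $|m(x)-1|\le\varepsilon^{1/4}$. Any other $x$ has $m(x)\le2\varepsilon^{-1/4}|m(x)-1|$. Each $x$ is the first coordinate of exactly $\rho b|Z|m(x)$ of the pairs counted by $\mathcal A(X,Y,Z)$. So all but an $O(\varepsilon^{1/4})$ fraction of these pairs have a good first coordinate.

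Define good $y$ in the same way, using $N$. By symmetry and (16), at least $(\zeta/20)ab|Q_0||Q_1|$ of the pairs have both coordinates good. Call these the *good pairs*.

Each good pair lies in $\mathcal X_g\times\mathcal Y_{g'}$ for exactly $|Q_2|^2$ choices of $(g,g')$. All these choices satisfy $g\in Q_2Q_0$ and $gg'\in Q_2Q_1Q_2$, so there are at most $4|Q_0||Q_1|$ of them altogether. Hence, in some $\mathcal X_g\times\mathcal Y_{g'}$, the good pairs have product measure at least $\zeta/320>e^{-r}$.

Restrict $M$ and $N$ to the good rows in $\mathcal X_g$ and $\mathcal Y_{g'}$. By Lemma 6, we may apply Lemma 5 with $\delta=O(\varepsilon^{1/4})$. For $\varepsilon$ small enough,
$$\|\mathbb E_{z\in Z}M(x,z)N(y,z)-1\|_r\le\frac1{2e}.$$
So the inner average is below $1/2$ only on a set of measure at most $e^{-r}$. Some good pair $(x,y)\in A$ therefore satisfies
$$\mathbb E_{z\in Z}M(x,z)N(y,z)\ge\tfrac12.$$

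Suppose that $z$ contributes to this average, and put $d=x^{-1}zy^{-1}$. Then $(x,dy)=(x,x^{-1}z)$ and $(xd,y)=(zy^{-1},y)$ both lie in $A$. Since $A$ is corner-free, $d=1$. Thus only $z=xy$ contributes, and $|Z|\le2/(\rho^2ab)$. By (13) and (18),
$$|Q_1|\le\frac{40}{\zeta\rho^2ab}\le e^{2\ell}.$$
But $Q_1$ has level at most $T$, so (2) gives $\log|G|\le2\ell+O_\varepsilon(L^{16}\log L)$. Since $\varepsilon$ is absolute, the main estimate follows. ∎

## 6. Deduction of Theorem 1 and Corollary 2

*Proof of Theorem 1.* By averaging, there are $u,v\in G$ such that
$$A=\{(x,y)\in H\times H:(ux,yv)\in S\}$$
is at least as dense in $H\times H$ as $S$ is in $G\times G$. A corner in $A$ gives a corner in $S$ with $d\in H\setminus\{1\}$.

Put $L=\lceil c(\log|H|/\log\log|H|)^{1/16}\rceil$. If $c$ is small and $m_0$ is large, then $L$ is large and $CL^{16}\log L<\log|H|$. The main estimate, applied to $H$, shows that $A$ contains a corner. ∎

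*Proof of Corollary 2.* Pyber [Py] proved that every finite group $G$ has an abelian subgroup $H$ with $\log|H|\ge c_0\sqrt{\log|G|}$, where $c_0>0$ is absolute. By Theorem 1, every subset of $H\times H$ of density at least $\alpha$ contains a corner. Let $S\subseteq G\times G$ have density at least $\alpha$.

For part 1, choose $u,v$ so that $\{(x,y)\in H\times H:(uy^{-1},xy^2v)\in S\}$ has density at least $\alpha$. A corner in this set gives three points of $S$ of the form
$$(uh,h'v),\qquad(uh,h'dv),\qquad(uhd^{-1},h'd^2v),$$
with $h,h',d\in H$ and $d\ne1$. They are distinct, and both identities hold because $H$ is abelian.

For part 2, argue in the same way with $\{(x,y)\in H\times H:(ux,vy)\in S\}$.

For part 3, we follow [JLLOS]. Given $U\subseteq G$ of density at least $\alpha$, apply part 2 to $\{(x,y):x^{-1}y\in U\}$. We obtain $w,\ wd,\ d^{-1}w\in U$ with $d\neq1$, and $(wd)(d^{-1}w)=w^2$. ∎

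## References

[Be] F. A. Behrend, *On sets of integers which contain no three terms in arithmetical progression*, Proc. Natl. Acad. Sci. USA 32 (1946), 331–332.

[Bo] J. Bourgain, *On triples in arithmetic progression*, Geom. Funct. Anal. 9 (1999), 968–984.

[CS] E. Croot and O. Sisask, *A probabilistic technique for finding almost-periods of convolutions*, Geom. Funct. Anal. 20 (2010), 1367–1396.

[F] Y. Fei, *Improved almost-periodicity bounds and the Bogolyubov–Ruzsa lemma*, arXiv:2611.38354.

[HKL] K. Hosseini, Z. Kelley and S. Lovett, *Improvements and barriers on the Bogolyubov–Ruzsa theorem*, arXiv:2612.03344.

[JLLOS] M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, *Quasipolynomial bounds for the corners theorem*, FOCS 2025; arXiv:2504.07006.

[KLM] Z. Kelley, S. Lovett and R. Meka, *Explicit separations between randomized and deterministic number-on-forehead communication*, STOC 2024.

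[KM] Z. Kelley and R. Meka, *Strong bounds for 3-progressions*, FOCS 2023; arXiv:2302.05537.

[Pe] G. Petridis, *New proofs of Plünnecke-type estimates for product sets in groups*, Combinatorica 32 (2012), 721–733.

[PRS] J. Polcyn, C. Reiher and T. Schoen, *The last Schoen theorem*, arXiv:2612.02101.

[Py] L. Pyber, *How abelian is a finite group?*, in The Mathematics of Paul Erdős I, Springer, 1997.

[Sh] I. D. Shkredov, *On a two-dimensional analog of Szemerédi's theorem in abelian groups*, arXiv:0705.0451.

[So] J. Solymosi, *Roth type theorems in finite groups*, arXiv:1201.3670.
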